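\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\scalar}[1]{\left\langle #1\right\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Large symmetric parts of convex bodies via exponential tilts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every convex body $K\subset\R^n$ with barycenter at the origin satisfies
\[
|K\cap -K|\ \ge\ \kappa^n\,|K|,\qquad \kappa=\frac{24\sqrt{10}}{125}=0.6071\ldots
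\]
The classical constant in this K\"ovner--Besicovitch problem is $1/2$, and the sharp thin-shell theorem with its small-ball consequences raises it to about $0.51$. The conjectured value, attained asymptotically by the simplex, is $2/e=0.7357\ldots$ Our bound closes slightly more than half of the gap on the logarithmic scale. It extends to all log-concave measures and to every center of reflection, where the loss is governed by the Cram\'er transform. The proof is elementary. It combines exponential tilts on a convex cone with a sharp inequality for the volume of ordered pairs in an order interval.
\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^n$, with volume $|K|$ and barycenter $b$. Define
\[
\Delta_{\rm KB}(K):=\max_{x\in\R^n}\frac{|K\cap(2x-K)|}{|K|},\qquad
\Delta_0(K):=\frac{|K\cap(2b-K)|}{|K|}\le\Delta_{\rm KB}(K).
\]
The first quantity is the K\"ovner--Besicovitch measure of symmetry: the largest proportion of $K$ that a centrally symmetric subset can occupy. In the plane its minimum is $2/3$, attained by the triangle \cite{Besicovitch}. For the simplex in $\R^n$ it equals $(2/e+o(1))^n$, as computed by F\'ary and R\'edei \cite{FaryRedei}. It is a longstanding conjecture that no convex body is less symmetric than the simplex; see Gr\"unbaum's survey \cite{Grunbaum}.

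\smallskip
Averaging over $x$ gives $\Delta_{\rm KB}(K)\ge 2^{-n}$ (Stein \cite{Stein}). V.~Milman and Pajor \cite{MilmanPajor} proved that also $\Delta_0(K)\ge2^{-n}$.

\subsection{Thin-shell and small-ball proofs}

The general improvements of $2^{-n}$ that we know of all come from concentration of mass. If $X,X'$ are independent and uniformly distributed in $K$, then the density of $(X+X')/2$ is at most $2^n\Delta_{\rm KB}(K)$ times that of $X$. Hence
\begin{equation}\label{eq:HSTV}
\P\left(\left|\frac{X+X'}{2}\right|\le r\right)\le 2^n\,\Delta_{\rm KB}(K)\;\P(|X|\le r)\qquad\forall r>0 .
\end{equation}
When $K$ is isotropic the left-hand side is not small for $r\approx\sqrt{n/2}$. An upper bound on the small-ball probability is therefore a lower bound on $\Delta_{\rm KB}(K)$.

\smallskip
Huang, Slomka, Tkocz and Vritsiou \cite{HSTV} used thin-shell estimates in this way to gain a factor $e^{c\sqrt n}$. Campos, van Hintum, Morris and Tiba \cite{CHMT} gained $e^{cn/L_K^2}$, where $L_K$ is the isotropic constant. Here $c>0$ denotes a universal constant. Since the solution of the Slicing problem \cite{KlartagLehec}, their bound reads $(1/2+c)^n$.

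\smallskip
The constant can now be made explicit. Starting from the sharp variance inequality of Chen and Klartag \cite{ChenKlartag}, Brazitikos and E.~Milman \cite{BrazitikosMilman} proved by Gaussian tilts that every isotropic log-concave vector obeys
\[
\P(|X|\le\varepsilon\sqrt n)\le\exp\left\{-\tfrac n8\left(1-\varepsilon^2+\varepsilon^2\log\varepsilon^2\right)\right\}\qquad\forall\varepsilon\in(0,1).
\]
Inserting this in \eqref{eq:HSTV} with $\varepsilon^2\downarrow1/2$ gives $\Delta_{\rm KB}(K)\ge(0.5096\ldots-o(1))^n$. This is still far from $(2/e)^n$. Note that \eqref{eq:HSTV} is saturated only when the comparison can be made on Euclidean balls. We dispense with the Euclidean structure altogether.

\subsection{Our results}

Throughout,
\[
\kappa:=\sqrt{\frac{1152}{3125}}=\frac{24\sqrt{10}}{125}=0.6071\ldots
\]

\begin{theorem}\label{thm:body}
For every $n\ge1$ and every convex body $K\subset\R^n$,
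\[
\Delta_{\rm KB}(K)\ \ge\ \Delta_0(K)\ \ge\ \kappa^n .
\]
\end{theorem}

More generally, let $\mu$ be a log-concave probability measure on $\R^n$ with density $f$, and let $X\sim\mu$. Denote its entropy and its Cram\'er transform by
\[
h(X):=-\int f\log f,\qquad
\Lambda^*(x):=\sup_{\theta\in\R^n}\left\{\scalar{\theta,x}-\log\E e^{\scalar{\theta,X}}\right\}.
\]
Recall that $\Lambda^*(\E X)=0$.

\begin{theorem}\label{thm:lc}
For every $x$ in the interior of the support of $\mu$,
\begin{equation}\label{eq:affinity}
\int_{\R^n}\sqrt{f(x+y)f(x-y)}\,dy\ \ge\ \kappa^n e^{-\Lambda^*(x)} .
\end{equation}
Moreover, the density of the sum of two independent copies of $X$ satisfies
\begin{equation}\label{eq:sum}
(f*f)(2\,\E X)\ \ge\ \kappa^n e^{-h(X)} .
\end{equation}
\end{theorem}

Theorem \ref{thm:body} is the case of \eqref{eq:affinity} in which $\mu$ is uniform on $K$ and $x=b$. For a product of one-sided exponential laws and $x=\E X$, both \eqref{eq:affinity} and \eqref{eq:sum} become equalities when $\kappa$ is replaced by $2/e$. We do not reach this conjectured constant. Remark \ref{rem:chains} isolates an inequality which would give it.

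\smallskip
As \eqref{eq:affinity} holds at every point, it may be integrated. Let $\depth(x)$ be the infimum of $\mu(H)$ over all half-spaces $H$ containing $x$.

\begin{corollary}\label{cor:depth}
Let $X,X_1,\dots,X_N$ be independent and uniformly distributed in a convex body $K\subset\R^n$. Then
\[
\E\depth(X)\le\E e^{-\Lambda^*(X)}\le(2\kappa)^{-n}\le(0.824)^n,
\qquad
\E\,\frac{|\conv(X_1,\dots,X_N)|}{|K|}\le N\,(0.824)^n .
\]
\end{corollary}

Thus $1.21^n$ random points span an exponentially small part of any convex body. Bounds of this type with small or unspecified exponents are due to Chakraborti, Tkocz and Vritsiou \cite{CTV} and to Brazitikos, Giannopoulos and Pafis \cite{BGP}.

\smallskip
The motivation in \cite{HSTV,CHMT} was Hadwiger's covering problem, and we make no claim on it here. To our recollection, a recent preprint of Gorodzha \cite{Gorodzha} obtains the optimal rate $2^{n+o(n)}$ for that problem directly, by an overlap-energy argument.

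\subsection{Proof Idea}

Lift $K$ to a convex cone $C\subset\R^d$. The body $K\cap-K$ then becomes the middle slice of an order interval $C\cap(m-C)$, whose volume is
\[
V(m):=(\one_C*\one_C)(m).
\]
The volume of $K$ is controlled by the partition function of the exponential tilts of $C$,
\[
Z(\theta):=\int_Ce^{-\scalar{\theta,x}}\,dx .
\]
The problem is to bound $V(m)$ from below by $Z(\theta)$ for a suitable $\theta$.

\smallskip
In Section \ref{sec:2} we show that two random points of an order interval are in increasing order with probability at most $2^{-d}$. This bounds the triple convolution $\one_C*\one_C*\one_C$ pointwise by $2^{-d}V^2$. In Section \ref{sec:3} we bound the $L^2$ norm of the tilted triple convolution from below. This norm does not distinguish sums from differences, so it may be computed from an \emph{even} log-concave function, for which a second inequality of Section \ref{sec:2} is available. Section \ref{sec:4} returns from cones to log-concave measures.

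\smallskip
Several devices are borrowed. The equality of the energies of sums and differences is standard in additive combinatorics \cite[Chapter 2]{TaoVu}, and as we recall it also underlies \cite{Gorodzha}. Exponential measures on the cone over a convex body are used as in Klartag \cite{KlartagMahler}. Both proofs in Section \ref{sec:2} are fiberwise symmetrizations, in the spirit of Brascamp, Lieb and Luttinger \cite{BLL}. The only tools quoted are the Brunn--Minkowski inequality, its functional form of Pr\'ekopa and Leindler, and Stirling's formula.

\section{Two symmetrization inequalities}\label{sec:2}

A cone $C\subset\R^d$ is called \emph{proper} if it is closed and convex, has non-empty interior, and contains no line. Write $x\preceq y$ when $y-x\in C$. For $s\in C$, the order interval
\[
[0,s]:=\{x:\ 0\preceq x\preceq s\}=C\cap(s-C)
\]
is compact and convex. Set
\begin{align*}
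V(s)&:=(\one_C*\one_C)(s)=|[0,s]|,\\
W(s)&:=(\one_C*\one_C*\one_C)(s)=|\{(x,y):\ 0\preceq x\preceq y\preceq s\}| .
\end{align*}
Both functions vanish outside $C$.

\begin{proposition}\label{prop:pairs}
For every proper cone $C\subset\R^d$ and every $s\in C$,
\[
W(s)\le2^{-d}\,V(s)^2 .
\]
Equality holds when $C$ is the positive orthant.
\end{proposition}

\begin{proof}
For $u\in\R^d$ define the convex sets
\[
F_u:=\{z:\ u-z\in[0,s],\ u+z\in[0,s]\},\qquad S_u:=F_u\cap C .
\]
The change of variables $(x,y)=(u-z,u+z)$ has Jacobian $2^d$, and $x\preceq y$ if and only if $z\in C$. Therefore
\begin{equation}\label{eq:fibers}
V(s)^2=2^d\int|F_u|\,du,\qquad W(s)=2^d\int|S_u|\,du .
\end{equation}
Let $z,z'\in S_u$. Since $z,z'\succeq0$, we have
\[
0\preceq u-z'\preceq u+(z-z')\preceq u+z\preceq s .
\]
Exchanging $z$ and $z'$ shows that $u-(z-z')\in[0,s]$ as well. Thus $S_u-S_u\subset F_u$. By the Brunn--Minkowski inequality,
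\[
|F_u|\ge|S_u-S_u|\ge2^d|S_u| ,
\]
and \eqref{eq:fibers} gives the assertion. For the orthant, $V(s)=\prod_is_i$ and $W(s)=\prod_i(s_i^2/2)$.
\end{proof}

We shall use the Pr\'ekopa--Leindler inequality in its midpoint form. If $\chi,\psi_1,\psi_2\ge0$ are measurable and $\chi(\frac{a+b}2)\ge\sqrt{\psi_1(a)\psi_2(b)}$ for all $a,b\in\R^d$, then $\int\chi\ge(\int\psi_1\int\psi_2)^{1/2}$.

\begin{proposition}\label{prop:three}
Let $G:\R^d\to[0,\infty)$ be even, log-concave and integrable. Then
\[
(G*G*G)(0)=\iint G(a)\,G(b)\,G(a+b)\,da\,db\ \ge\ 3^{-d}\,G(0)\left(\int G\right)^2 .
\]
\end{proposition}

\begin{proof}
Fix $u\in\R^d$ and put
\[
\chi_u(t):=G(t+u)\,G(t-u)\,G(2t),\qquad\psi_u(t):=G(3(t+u))\,G(t-u).
\]
Given $t_1,t_2\in\R^d$, let $t=(t_1-t_2)/2$, $A_i=3(t_i+u)$ and $B_i=t_i-u$. We have three convex combinations:
\begin{align*}
t+u&=\tfrac16A_1+\tfrac12(-B_2)+\tfrac13\cdot0,\\
t-u&=\tfrac16(-A_2)+\tfrac12B_1+\tfrac13\cdot0,\\
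2t&=\tfrac13A_1+\tfrac13(-A_2)+\tfrac13\cdot0 .
\end{align*}
Apply log-concavity to each line, use evenness, and multiply. Each of $A_1,A_2,B_1,B_2$ receives total weight $1/2$, and the origin receives total weight $1$. Hence
\[
\chi_u\!\left(\frac{t_1-t_2}{2}\right)\ge G(0)\sqrt{\psi_u(t_1)\,\psi_u(t_2)} .
\]
The Pr\'ekopa--Leindler inequality, with $\psi_1=G(0)\psi_u$ and $\psi_2=G(0)\psi_u(-\,\cdot)$, yields
\[
\int\chi_u\ge G(0)\int\psi_u .
\]
Now integrate over $u$. The maps $(t,u)\mapsto(t+u,t-u)$ and $(t,u)\mapsto(3(t+u),t-u)$ have Jacobians $2^d$ and $6^d$, respectively. It follows that
\[
2^{-d}\iint G(a)\,G(b)\,G(a+b)\,da\,db\ge6^{-d}\,G(0)\left(\int G\right)^2 .\qedhere
\]
\end{proof}

\section{Order intervals and exponential tilts}\label{sec:3}

We use Stirling's formula in the form
\begin{equation}\label{eq:stirling}
\Gamma(x)=\sqrt{2\pi}\,x^{x-1/2}e^{-x+r(x)},\qquad r\text{ positive and decreasing on }(0,\infty).
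\end{equation}

\begin{theorem}\label{thm:cone}
Let $C\subset\R^d$ be a proper cone and let $m$ be an interior point of $C$. There exists $\theta\in\R^d$ with $\scalar{\theta,m}=d$ and
\begin{equation}\label{eq:VZ}
V(m)\ \ge\ \left(\frac{e\kappa}{2}\right)^dZ(\theta).
\end{equation}
Consequently, every random vector $Y$ with values in $C$, mean $m$ and finite entropy satisfies
\begin{equation}\label{eq:Vh}
V(m)\ \ge\ \left(\frac\kappa2\right)^de^{h(Y)} .
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Choice of the tilt.}
The function $V$ is log-concave by the Brunn--Minkowski inequality. It is positive in the interior of $C$ and homogeneous of degree $d$. Let $\theta$ be a supergradient of $\log V$ at $m$, so that
\begin{equation}\label{eq:tangent}
V(s)\le V(m)\,e^{\scalar{\theta,s-m}}\qquad\forall s\in\R^d .
\end{equation}
Taking $s=tm$ gives $d\log t\le(t-1)\scalar{\theta,m}$ for all $t>0$, which forces $\scalar{\theta,m}=d$.

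Let $s\in C\setminus\{0\}$. The interval $[0,m+ts]$ contains the Minkowski sum $[0,m]+\conv\{0,ts\}$, whose volume tends to infinity with $t$. By \eqref{eq:tangent}, $\scalar{\theta,s}>0$. In particular $Z:=Z(\theta)$ is finite. Applying \eqref{eq:tangent} at the point $ds/\scalar{\theta,s}$ and using homogeneity, we obtain
\begin{equation}\label{eq:power}
V(s)\le V(m)\left(\frac{\scalar{\theta,s}}{d}\right)^d\qquad\forall s\in C .
\end{equation}
Introduce the tilted probability density and its triple convolution,
\[
\rho(x):=\frac1Z\,e^{-\scalar{\theta,x}}\one_C(x),\qquad
p(s):=(\rho*\rho*\rho)(s)=\frac{1}{Z^3}\,W(s)\,e^{-\scalar{\theta,s}} .
\]
We estimate $\int p^2$ from both sides.

\medskip
\noindent\textbf{Lower bound.}
Write $\check\rho(x)=\rho(-x)$ and $G:=\rho*\check\rho$. This is an even probability density, and it is log-concave, being a convolution of log-concave functions. Since $Z(t\theta)=t^{-d}Z$ for $t>0$,
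\[
G(0)=\int\rho^2=\frac{Z(2\theta)}{Z^2}=\frac{2^{-d}}{Z}.
\]
Convolution is commutative, so $p*\check p=G*G*G$. Proposition \ref{prop:three} therefore gives
\begin{equation}\label{eq:lower}
\int p^2=(p*\check p)(0)\ge3^{-d}\,G(0)=\frac{6^{-d}}{Z}.
\end{equation}

\medskip
\noindent\textbf{Upper bound.}
By Proposition \ref{prop:pairs} and \eqref{eq:power},
\[
p(s)\le\frac{V(m)^2}{2^d\,d^{2d}\,Z^3}\,\scalar{\theta,s}^{2d}e^{-\scalar{\theta,s}}\qquad\forall s\in C .
\]
Let $S$ have density $p$, and put $T=\scalar{\theta,S}$. For $\lambda>0$,
\[
\E e^{-\lambda T}=\left(\frac{Z((1+\lambda)\theta)}{Z}\right)^3=(1+\lambda)^{-3d},
\]
so $T$ has the Gamma density $t^{3d-1}e^{-t}/\Gamma(3d)$. Hence
\begin{equation}\label{eq:upper}
\int p^2=\E\,p(S)\le\frac{V(m)^2}{2^d\,d^{2d}\,Z^3}\,\E\left[T^{2d}e^{-T}\right]
=\frac{V(m)^2}{2^d\,d^{2d}\,Z^3}\cdot\frac{\Gamma(5d)}{2^{5d}\,\Gamma(3d)} .
\end{equation}

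\medskip
\noindent\textbf{Conclusion.}
Comparing \eqref{eq:lower} with \eqref{eq:upper} and using \eqref{eq:stirling},
\[
\frac{V(m)^2}{Z^2}\ge\left(\frac{32}{3}\right)^d\frac{d^{2d}\,\Gamma(3d)}{\Gamma(5d)}
\ge\left(\frac{32}{3}\cdot\frac{27e^2}{3125}\right)^d
=\left(\frac{288\,e^2}{3125}\right)^d=\left(\frac{e\kappa}{2}\right)^{2d}.
\]
This is \eqref{eq:VZ}. Finally, the relative entropy of $Y$ with respect to $\rho$ is non-negative, so
\[
h(Y)\le-\E\log\rho(Y)=\log Z+\scalar{\theta,m}=\log Z+d ,
\]
and \eqref{eq:Vh} follows.
\end{proof}

\begin{remark}
For the orthant one has $V(m)=Z(\theta)$, whereas $e\kappa/2=0.8252\ldots$ In that case Proposition \ref{prop:pairs} loses nothing, and Proposition \ref{prop:three} loses a factor $(9/8)^d$ in \eqref{eq:lower}. The rest of the loss is in \eqref{eq:power}.
\end{remark}

\begin{remark}\label{rem:chains}
Proposition \ref{prop:pairs} is the case $k=2$ of the following statement, which we cannot prove for larger $k$:
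\begin{equation}\label{eq:chains}
|\{(x_1,\dots,x_k):\ 0\preceq x_1\preceq\dots\preceq x_k\preceq s\}|\le\frac{V(s)^k}{(k!)^d}\qquad\forall s\in C .
\end{equation}
Suppose \eqref{eq:chains} holds for all proper cones and arbitrarily large $k$. Its left-hand side is the $(k+1)$-fold convolution of $\one_C$. Integrating against $e^{-\scalar{\theta,s}}$ and using \eqref{eq:power} gives
\[
Z^{k}\le V(m)^k\,\frac{\Gamma((k+1)d)}{\Gamma(d)\,d^{kd}\,(k!)^d}.
\]
The $k$-th root of the last fraction tends to $1$, so $V(m)\ge Z$. All our results would then hold with the optimal constant $2/e$ in place of $\kappa$.
\end{remark}

\section{The log-concave case}\label{sec:4}

All the statements of the Introduction follow from the next proposition.

\begin{proposition}\label{prop:general}
Let $F=e^{-\varphi}$ be an upper semi-continuous log-concave function on $\R^n$ with $0<\int F<\infty$. Let $X$ be a random vector with a density, such that $\E|X|$, $\E|\varphi(X)|$ and $h(X)$ are finite. Put $x=\E X$. Then
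\[
A:=\int_{\R^n}\sqrt{F(x+y)F(x-y)}\,dy\ \ge\ \kappa^n\exp\{h(X)-\E\varphi(X)\}.
\]
\end{proposition}

\begin{proof}
After a translation we may assume $x=0$. Write $\tau=\E\varphi(X)$ and $d=n+2$.

\medskip
\noindent\textbf{From the function to a convex set.}
Consider the translated epigraph
\[
Q:=\{(y,r)\in\R^n\times\R:\ r\ge\varphi(y)-\tau-1\}\subset\R^{d-1}.
\]
It is closed and convex, with non-empty interior. As $F$ is integrable, $\varphi$ is bounded below and tends to infinity at infinity, so $Q$ contains no line. Let $E$ be a standard exponential variable independent of $X$. The vector
\[
\xi:=(X,\ \varphi(X)+E-\tau-1)
\]
takes values in $Q$, has mean zero, and satisfies $h(\xi)=h(X)+1$. Using $(1+u)_+\le e^u$, we get
\begin{equation}\label{eq:epi}
|Q\cap-Q|=\int\big(2\tau+2-\varphi(y)-\varphi(-y)\big)_+\,dy\le2e^\tau A .
\end{equation}

\medskip
\noindent\textbf{From the convex set to a cone.}
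The closure $C$ of $\{(tq,t):q\in Q,\ t>0\}$ is a proper cone in $\R^d$. Let $T$ be independent of $\xi$, with density $t^{d-1}e^{-t}/\Gamma(d)$, and put $Y=(T\xi,T)$. Then $Y\in C$ and $m:=\E Y=(0,d)$. Since $Y$ has a density, its mean lies in the interior of $C$. By the chain rule for entropy,
\begin{equation}\label{eq:hY}
h(Y)=h(T)+h(\xi)+(d-1)\,\E\log T=h(X)+1+d+\log\Gamma(d).
\end{equation}

For $0<t<d$, the slice of $[0,m]$ at height $t$ is $tQ\cap-(d-t)Q$. Its volume is a log-concave function of $t$ by the Brunn--Minkowski inequality. The slices at heights $t$ and $d-t$ are negatives of each other, so the largest volume occurs at $t=d/2$. Therefore
\begin{equation}\label{eq:slice}
V(m)\le d\left(\frac d2\right)^{d-1}|Q\cap-Q|=2\left(\frac d2\right)^{d}|Q\cap-Q| .
\end{equation}
Combining \eqref{eq:Vh}, \eqref{eq:epi}, \eqref{eq:hY} and \eqref{eq:slice}, and then using \eqref{eq:stirling}, we arrive at
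\begin{equation}\label{eq:almost}
A\ge\frac e4\,\kappa^{d}\,\frac{e^d\,\Gamma(d)}{d^d}\,e^{h(X)-\tau}
\ge\frac{e\kappa^2}{4}\sqrt{\frac{2\pi}{n+2}}\;\kappa^n\,e^{h(X)-\tau}.
\end{equation}

\medskip
\noindent\textbf{Removing the prefactor.}
Apply \eqref{eq:almost} in dimension $nN$ to the function $F(y_1)\cdots F(y_N)$ and to $N$ independent copies of $X$. This replaces $A$ by $A^N$, and $h(X)-\tau$ by $N(h(X)-\tau)$. Take $N$-th roots and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:body} and \ref{thm:lc}]
Changing $f$ on a null set, we may assume that it is upper semi-continuous. Let $x$ lie in the interior of the support, and write $\Lambda(\theta)=\log\int e^{\scalar{\theta,y}}f(y)\,dy$.

An integrable log-concave function decays exponentially, so the set $\{\Lambda<\infty\}$ is open. The function $\scalar{\theta,x}-\Lambda(\theta)$ is upper semi-continuous. It tends to $-\infty$ as $|\theta|\to\infty$, because $x$ is interior to the support. It thus attains its maximum $\Lambda^*(x)$ at some $\theta$ with $\nabla\Lambda(\theta)=x$.

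Let $X_\theta$ have the log-concave density $e^{\scalar{\theta,y}-\Lambda(\theta)}f(y)$. Then $\E X_\theta=x$ and
\[
h(X_\theta)+\E\log f(X_\theta)=\Lambda(\theta)-\scalar{\theta,x}=-\Lambda^*(x).
\]
Proposition \ref{prop:general}, applied to $F=f$ and $X_\theta$, gives \eqref{eq:affinity}.

For \eqref{eq:sum}, apply the proposition to $F=f^2$ and $X\sim\mu$. Here $A=(f*f)(2\,\E X)$ and $h(X)-\E\varphi(X)=-h(X)$.

Finally, when $f=\one_K/|K|$, inequality \eqref{eq:affinity} reads
\begin{equation}\label{eq:macbeath}
|K\cap(2x-K)|\ge\kappa^n\,|K|\,e^{-\Lambda^*(x)}\qquad\forall x\in\operatorname{int}K .
\end{equation}
At the barycenter this is Theorem \ref{thm:body}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:depth}]
We have
\[
\int|K\cap(2x-K)|\,dx=\int(\one_K*\one_K)(2x)\,dx=2^{-n}|K|^2 .
\]
Integrating \eqref{eq:macbeath} over $K$ therefore gives $\E e^{-\Lambda^*(X)}\le(2\kappa)^{-n}$. Markov's inequality, applied to $e^{\scalar{\theta,X}}$, shows that $\depth(x)\le e^{-\Lambda^*(x)}$.

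If $x\in\conv(X_1,\dots,X_N)$, then every half-space containing $x$ contains one of the $X_i$. This event thus has probability at most $N\depth(x)$. Averaging over $x\in K$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Besicovitch} A.~S. Besicovitch, \emph{Measure of asymmetry of convex curves}, J. London Math. Soc. 23 (1948), 237--240.

\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb and J.~M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974), 227--237.

\bibitem{BGP} S. Brazitikos, A. Giannopoulos and M. Pafis, \emph{Half-space depth of log-concave probability measures}, Probab. Theory Related Fields 188 (2024).

\bibitem{BrazitikosMilman} S. Brazitikos and E. Milman, \emph{Thin-Shell implies small-ball deviation via Gaussian tilts}, arXiv:2608.20816.

\bibitem{CHMT} M. Campos, P. van Hintum, R. Morris and M. Tiba, \emph{Towards Hadwiger's conjecture via Bourgain slicing}, Int. Math. Res. Not. (2024).

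\bibitem{CTV} D. Chakraborti, T. Tkocz and B.-H. Vritsiou, \emph{A note on volume thresholds for random polytopes}, Geom. Dedicata 213 (2021).

\bibitem{ChenKlartag} Y. Chen and B. Klartag, \emph{Digesting the proof of the sharp thin-shell inequality}, arXiv:2607.23307.

\bibitem{FaryRedei} I. F\'ary and L. R\'edei, \emph{Der zentralsymmetrische Kern und die zentralsymmetrische H\"ulle von konvexen K\"orpern}, Math. Ann. 122 (1950), 205--220.

\bibitem{Gorodzha} Y. Gorodzha, \emph{Fractional illumination and the optimal exponential rate in Hadwiger's covering conjecture}, preprint, 2026 (cited from memory; not used in any proof).

\bibitem{Grunbaum} B. Gr\"unbaum, \emph{Measures of symmetry for convex sets}, Proc. Sympos. Pure Math. VII, Amer. Math. Soc., 1963, 233--270.

\bibitem{HSTV} H. Huang, B.~A. Slomka, T. Tkocz and B.-H. Vritsiou, \emph{Improved bounds for Hadwiger's covering problem via thin-shell estimates}, J. Eur. Math. Soc. 24 (2022), 1431--1448.

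\bibitem{KlartagMahler} B. Klartag, \emph{Isotropic constants and Mahler volumes}, Adv. Math. 330 (2018), 74--108.

\bibitem{KlartagLehec} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

\bibitem{MilmanPajor} V.~D. Milman and A. Pajor, \emph{Entropy and asymptotic geometry of non-symmetric convex bodies}, Adv. Math. 152 (2000), 314--335.

\bibitem{Stein} S.~K. Stein, \emph{The symmetry function in a convex body}, Pacific J. Math. 6 (1956), 145--148.

\bibitem{TaoVu} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
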